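\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\dist{dist}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\mathdef{\textsf}

\title{Recurrence of random walks on homogeneous spaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which compactly supported random walks on the space of lattices over a local field of positive characteristic are recurrent from every starting point. No hypothesis is made on the Zariski closure of the support: the only obstructions come from subspaces with finite orbit. The proof replaces complete reducibility, which fails in this setting, by a system of norms attached to the Furstenberg--Kifer filtration. As an application, we prove in every positive characteristic the conjecture of Eskin and Margulis on walks whose Zariski closure is generated by unipotent subgroups, for all lattices in semisimple groups. In this generality the conjecture is false over the real numbers.
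\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper describes when a random walk on a finite-volume homogeneous space over a local function field can lose mass in the cusps. Let $\Gamma$ be a lattice in a semisimple group $G$ over a local field, and let $\mu$ be a probability measure on $G$. Write $\Delta$ for the closed subgroup generated by the support of $\mu$ and $H$ for its Zariski closure. Put $L_n=g_n\cdots g_1$, where the $g_i$ are independent with law $\mu$. Roughly, the walk on $G/\Gamma$ is recurrent if, for \emph{every} starting point $x$, the laws of the points $L_nx$ form a tight family (see Definition \ref{recdef}).

We first recall what is known in characteristic zero. Eskin and Margulis \cite{EM04} proved recurrence when $H$ is sufficiently large, for instance when $H=G$, and conjectured that it is enough for $H$ to be generated by unipotent elements. Benoist and Quint \cite{BQ12} proved the conjecture for semisimple $H$, in products of real and $p$-adic groups, assuming an exponential moment. In the real case B\'enard and de Saxc\'e \cite{BdS22} weakened this to a first moment. The full conjecture is false over $\mathbb{R}$: Breuillard \cite{Bre04} showed that a non-centered walk with bounded steps on a one-parameter unipotent group can lose mass.

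In positive characteristic there are non-divergence theorems for polynomial trajectories \cite{Gho07} and for horospherical actions on trees \cite{CFS22}, and there are examples of escape of mass with no analogue in characteristic zero \cite{KPS17}. For random walks, the method of \cite{EM04} adapts when all the relevant vectors are expanded on average. We know of no published result beyond that case. The method of \cite{BQ12} and \cite{BdS22} begins by decomposing exterior powers into $H$-isotypic components, and this step is not available. Already for $H=\SL_2$ acting on $\mathfrak{gl}_2$ in characteristic $2$, the invariant vectors have no invariant complement.

Our first theorem settles the problem on the space of lattices for all walks with bounded steps. Let $F=\mathbb{F}_q((t^{-1}))$ and $X_d=\SL_d(F)/\SL_d(\mathbb{F}_q[t])$. For a subspace $W\subset F^d$ let $v_W$ be a generator of its top exterior power. By a theorem of Furstenberg and Kifer, the limit
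\[
\beta(W)=\lim_{n\to\infty}\frac1n\log|L_nv_W|
\]
exists almost surely and is not random. If $W$ is $\Delta$-invariant, it equals $\int\log|\det(g|_W)|\,d\mu(g)$. We call $W$ \mathdef{expanded} if $\beta(W)>0$, and \mathdef{bounded} if the orbit $\Delta v_W$ is bounded.

\begin{theorem}\label{mainA}
Let $\mu$ be a compactly supported probability measure on $\SL_d(F)$. The following are equivalent:
\begin{enumerate}
\item The walk on $X_d$ is recurrent.
\item Every subspace of $F^d$ with finite $\Delta$-orbit is expanded or bounded.
\item Every subspace of $F^d$ is expanded or bounded.
\end{enumerate}
If they hold, there are $\alpha>0$ and constants $C_x$, for $x\in X_d$, such that for all $n\geq0$ and $\delta>0$
\[
\PP(L_nx\text{ contains a nonzero vector of norm}<\delta)\leq C_x\delta^{\alpha}.
\]
The walk is uniformly recurrent if and only if every nonzero proper subspace is expanded.
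\end{theorem}

Our second theorem is the conjecture of Eskin and Margulis in positive characteristic. We say that $H^\circ$ is \mathdef{unipotently generated} if $H^\circ_{\overline F}$ is generated by its connected unipotent subgroups. Equivalently, the solvable radical of $H^\circ_{\overline F}$ is unipotent.

\begin{theorem}\label{mainB}
Let $\mathbf{G}$ be a connected semisimple group over a local field $F$ of positive characteristic, $\Gamma$ a lattice in $G=\mathbf{G}(F)$, and $\mu$ a probability measure on $G$. The walk on $G/\Gamma$ is recurrent in each of the following cases:
\begin{enumerate}
\item[(a)] $\mu$ has compact support and $H^\circ$ is unipotently generated;
\item[(b)] $\mu$ has a finite first moment and $H^\circ$ is semisimple.
\end{enumerate}
\end{theorem}

There is no restriction on the characteristic $p$, and $\Gamma$ need not be arithmetic. Products of groups over several local fields of characteristic $p$ are included, by restriction of scalars. In case (a), compact support cannot be weakened to the finiteness of all exponential moments (Proposition \ref{sharp}).

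The proofs have two main ingredients. The first takes the place of the isotypic decomposition. We attach to each representation a system of norms $\{N_s\}_{s\geq0}$, where $N_s(v)$ predicts the size of $v$ after $s$ steps of the walk. These norms depend on an invariant filtration and need no invariant splitting. We show that they are multiplicative under tensor products, up to constants independent of $s$. This yields a version of the ``mother inequality'' of \cite{BQ12} for an arbitrary group $H$.

The second ingredient is the implication from (2) to (3) in Theorem \ref{mainA}. Under (2), the subspaces with $\beta(W)=0$ are closed under sum and intersection. We construct a maximal chain of them that consists of bounded subspaces, and then show by a Jordan--H\"older argument that all of them are bounded. The last step uses the ultrametric inequality, which is why Breuillard's example has no counterpart with bounded steps here.

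The remaining architecture comes from earlier work. Combining covolumes of sublattices by means of concave weights is due to Eskin, Margulis and Mozes \cite{EMM98}. Our height function is modelled on those of \cite{BQ12} and \cite{BdS22}. The use of stochastic domination to handle a first moment is due to \cite{BdS22}.

\subsection{Overview}
In \S\ref{Prelim} we define recurrence and state the results on random matrix products and polynomial equations that we use. The system of norms is constructed in \S\ref{Norms}, and the subspaces of exponent zero are studied in \S\ref{Zero}. In \S\ref{Drift} we build a height function and prove a general recurrence criterion. We apply it in \S\ref{Applications}, first to the space of lattices and then to arbitrary $G/\Gamma$. Appendix \ref{FK} proves the form of the Furstenberg--Kifer theorem that we need over $F$.

\subsection{Notation and terminology}
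Throughout, $F=\mathbb{F}_q((t^{-1}))$, with ring of integers $\mathcal{O}$, and $A=\mathbb{F}_q[t]$. Every local field of positive characteristic has this form. Vector spaces are finite-dimensional and carry ultrametric norms $|\cdot|$, and $\|\cdot\|$ denotes operator norms. We assume $d\geq2$ and abbreviate $\bigwedge^kF^d$ to $\Lambda^k$. A vector of an exterior power is \mathdef{decomposable} if it is a multiple of some $v_W$. We write $f\ll f'$ if $f\leq Cf'$ for a constant $C$, and $f\asymp f'$ if $f\ll f'\ll f$.

For $g\in\SL_d(F)$ put $\ell(g)=1+\log\max(\|g\|,\|g^{-1}\|)$. Then $\ell\geq1$ and $\ell(gh)\leq\ell(g)+\ell(h)$. A measure has a \mathdef{finite first moment} if $\ell$ is integrable; on a general semisimple group this is tested in a faithful representation. The symbols $\Delta$, $H$, $g_i$ and $L_n$ keep the meanings given above.

\section{Preliminaries}\label{Prelim}

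\subsection{Recurrence}

\begin{definition}\label{recdef}
The walk on $X=G/\Gamma$ is \mathdef{recurrent} if for every $x\in X$ and $\varepsilon>0$ there is a compact set $K\subset X$ such that
\begin{enumerate}
\item $\PP(L_nx\in K)\geq1-\varepsilon$ for all $n\geq0$;
\item almost surely, $\liminf_n\frac1n\#\{j\leq n:L_jx\in K\}\geq1-\varepsilon$.
\end{enumerate}
It is \mathdef{uniformly recurrent} if for every $\varepsilon>0$ there is a single compact set $K$ such that $\liminf_n\PP(L_nx\in K)\geq1-\varepsilon$ for all $x$.
\end{definition}

Whenever we show that a walk is not recurrent, it is property (1) that fails. Recurrence passes to finite products, to images under continuous equivariant surjections, and to the source of a proper equivariant map. In particular it depends only on the commensurability class of $\Gamma$.

We view $X_d$ as the set of $A$-modules $gA^d$ with $g\in\SL_d(F)$. By Mahler's criterion, a subset of $X_d$ is relatively compact if and only if the nonzero vectors of its members have norms bounded away from zero. In that case the same holds for the nonzero vectors of their exterior powers.

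\subsection{Random matrix products}
From here to the end of \S\ref{Zero}, $\mu$ is a probability measure on $\SL_d(F)$ with a finite first moment. A \mathdef{representation} means a representation of $\Delta$ obtained from $F^d$ by tensor operations and subquotients. Its top Lyapunov exponent is
\[
\lambda(V)=\inf_n\frac1n\EE\log\|L_n\|_V=\lim_n\frac1n\log\|L_n\|_V\quad\text{almost surely}.
\]
For $v\in V$ let $\beta(v)$ be the top exponent of the span of $\Delta v$, with $\beta(0)=-\infty$. Put
\[
V_{<b}=\{v:\beta(v)<b\},\qquad V_{\leq b}=\{v:\beta(v)\leq b\},\qquad |v|_b=\dist(v,V_{<b}).
\]
The next statement is essentially that of \cite{FK83}, and is proved in Appendix \ref{FK}.

\begin{proposition}\label{FKprop}
Let $V$ be a representation.
\begin{enumerate}
\item The sets $V_{<b}$ and $V_{\leq b}$ are invariant subspaces, and $\beta$ takes finitely many values on $V\smallsetminus\{0\}$.
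\item For $v\neq0$ we have $\frac1n\log|L_nv|\to\beta(v)$ almost surely.
\item For all $b\in\mathbb{R}$ and $\eta>0$, the probability that $|L_nv|_b<e^{n(b-\eta)}|v|_b$ tends to $0$ as $n\to\infty$, uniformly in $v\in V$.
\end{enumerate}
\end{proposition}

We call the values in (1) the \mathdef{exponents} of $V$. It follows from (2) that
\begin{equation}\label{betarules}
\beta(v\otimes v')=\beta(v)+\beta(v'),\qquad\beta(Tv)\leq\beta(v)
\end{equation}
for every equivariant linear map $T$. If $v\neq0$ has a bounded orbit, then $\Delta$ preserves a norm on the span of that orbit, so $\beta(v)=0$.

We also need Furstenberg's positivity theorem \cite{Fur63}, which is proved over every local field in \cite[Chapter 4]{BQ16}. An action is \mathdef{strongly irreducible} if it preserves no finite union of nonzero proper subspaces.

\begin{theorem}\label{Furst}
If $\Delta$ acts strongly irreducibly on $V$ with unbounded image in $\PGL(V)$, then
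\[
\lambda(V)>\frac1{\dim V}\int\log|\det(g|_V)|\,d\mu(g).
\]
\end{theorem}

Finally we recall induced walks \cite[Chapter 5]{BQ16}. Let $\Delta'\subset\Delta$ be an open subgroup of finite index, and let $0<n_1<n_2<\cdots$ be the times at which $L_n\in\Delta'$. The gaps between these times are independent and identically distributed, with an exponential tail. The sequence $L_{n_j}$ is a random walk on $\Delta'$. Its step distribution $\mu'$ has a finite first moment, and the support of $\mu'$ generates $\Delta'$ topologically. By Proposition \ref{FKprop}(2), replacing $\mu$ by $\mu'$ multiplies $\beta$ by the positive constant $\EE n_1$.

\subsection{Approximate zeros}
Greenberg's theorem \cite{Gre66} says the following. Given finitely many polynomials over $\mathcal{O}$, there are constants $c,c'$ such that, for large $\nu$, every common zero modulo $t^{-\nu}$ is congruent to an exact common zero modulo $t^{-(\lfloor\nu/c\rfloor-c')}$. Apply this to the Pl\"ucker equations together with a set of linear equations. After rescaling vectors, we obtain:

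\begin{lemma}\label{Greenberg}
Let $E\subset\Lambda^k$ be a subspace. There are $C,\theta>0$ such that for every nonzero decomposable $w\in\Lambda^k$ there is a decomposable $z\in E$, possibly zero, with
\[
\frac{|w-z|}{|w|}\leq C\left(\frac{\dist(w,E)}{|w|}\right)^{\theta}.
\]
\end{lemma}

\section{A system of norms}\label{Norms}
In this section we construct the norms that replace the isotypic decomposition. No assumption is made on $H$.

\subsection{Multiplicativity}

\begin{definition}
For a representation $V$ and a real number $s\geq0$, put
\[
N_s(v)=\max_b e^{sb}|v|_b,
\]
where $b$ runs over the exponents of $V$.
\end{definition}

Each $N_s$ is a norm, and $N_0=|\cdot|$. If $v\in V_{\leq b}$, then $N_s(v)\leq e^{sb}|v|$.

\begin{proposition}\label{mult}
Let $V,V'$ be representations and $T\colon V\to V'$ an equivariant linear map. Then
\[
N_s(Tv)\ll N_s(v),\qquad N_s(v\otimes v')\asymp N_s(v)N_s(v'),
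\]
with constants independent of $s\geq0$, $v\in V$ and $v'\in V'$.
\end{proposition}

\begin{proof}
Choose a vector space splitting $V=\bigoplus_bV_b$ with $V_{\leq b}=\bigoplus_{c\leq b}V_c$, and likewise for $V'$. These splittings need not be invariant. Write $v=\sum v_b$. Since $|v|_b\asymp\max_{c\geq b}|v_c|$ and $s\geq0$, we have
\begin{equation}\label{split}
N_s(v)\asymp\max_be^{sb}|v_b|.
\end{equation}
By \eqref{betarules}, $Tv_b\in V'_{\leq b}$ and $v_b\otimes v'_{b'}\in(V\otimes V')_{\leq b+b'}$. Both upper bounds follow.

Suppose that the lower bound fails. Then there is a sequence of triples $(s,v,v')$ with $v,v'\neq0$ along which $N_s(v\otimes v')=o(P)$, where $P=N_s(v)N_s(v')$. Pass to a subsequence along which every ratio $e^{sc}|v_c|/N_s(v)$ converges. By \eqref{split} some limit is nonzero; let $b$ be the largest $c$ for which this happens. Define $b'$ in the same way for $v'$.

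We estimate $e^{s(b+b')}|v_c\otimes v'_{c'}|_{b+b'}$ for each pair $(c,c')$. It vanishes if $c+c'<b+b'$. If $c+c'\geq b+b'$ and $(c,c')\neq(b,b')$, then $c>b$ or $c'>b'$, so it is
\[
\ll e^{sc}|v_c|\cdot e^{sc'}|v'_{c'}|=o(P).
\]
It remains to treat $(b,b')$. For nonzero $y\in V_b$ and $y'\in V'_{b'}$, formula \eqref{betarules} gives $\beta(y\otimes y')=b+b'$, so $|y\otimes y'|_{b+b'}>0$. The projective spaces of $V_b$ and $V'_{b'}$ are compact, and therefore $|y\otimes y'|_{b+b'}\gg|y||y'|$. Thus the term $(b,b')$ is $\gg P$. Summing over $(c,c')$ gives
\[
N_s(v\otimes v')\geq e^{s(b+b')}|v\otimes v'|_{b+b'}\gg P,
\]
a contradiction.
\end{proof}

\subsection{Submodularity}

\begin{corollary}\label{mother}
Let $u\in\Lambda^i$, $y\in\Lambda^j$ and $y'\in\Lambda^{j'}$ be decomposable. Then, uniformly in these vectors and in $s\geq0$,
\[
N_s(u)\,N_s(u\wedge y\wedge y')\ll N_s(u\wedge y)\,N_s(u\wedge y').
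\]
Moreover, for all subspaces $W,W'\subset F^d$,
\begin{equation}\label{submod}
\beta(W\cap W')+\beta(W+W')\leq\beta(W)+\beta(W').
\end{equation}
\end{corollary}

\begin{proof}
Consider the equivariant map
\[
\Lambda^{i+j}\otimes\Lambda^{i+j'}\to\Lambda^i\otimes\Lambda^j\otimes\Lambda^{i+j'}\to\Lambda^i\otimes\Lambda^{i+j+j'}
\]
given by comultiplication on the first factor, followed by multiplication of the last two. The comultiplication of $u\wedge y$ is a signed sum over the ways of distributing its $i+j$ factors. Every term that places a factor of $u$ in $\Lambda^j$ is killed by multiplication with $u\wedge y'$. So the map sends $(u\wedge y)\otimes(u\wedge y')$ to $\pm u\otimes(u\wedge y\wedge y')$.

The first claim now follows from Proposition \ref{mult}. The second follows from \eqref{betarules}, on taking $u=v_{W\cap W'}$, $u\wedge y=v_W$ and $u\wedge y'=v_{W'}$.
\end{proof}

\section{Subspaces of exponent zero}\label{Zero}
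This section is devoted to the following result.

\begin{proposition}\label{dichotomy}
Suppose that $\mu$ has compact support, or that $H^\circ$ is reductive. If every subspace of $F^d$ with finite $\Delta$-orbit is expanded or bounded, then every subspace of $F^d$ is expanded or bounded.
\end{proposition}

We assume the condition on finite orbits throughout the section. The hypothesis on the support or on $H^\circ$ is used only at the very end. Let $\mathcal{L}$ be the set of subspaces $W\subset F^d$ with $\beta(W)=0$. It is stable under $\Delta$ and contains $0$ and $F^d$.

\subsection{A maximal chain}

\begin{lemma}\label{latticelem}
Every subspace satisfies $\beta(W)\geq0$, and $\mathcal{L}$ is closed under sum and intersection.
\end{lemma}

\begin{proof}
The function $\beta$ takes finitely many values on subspaces. By \eqref{submod}, the set of its minimizers is closed under sum and intersection. The sum of all minimizers is then a $\Delta$-invariant minimizer. It is expanded or bounded, so the minimum is nonnegative. Since $\beta(F^d)=0$, the set of minimizers is $\mathcal{L}$.
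\end{proof}

\begin{lemma}\label{chain}
Suppose that $H$ is connected. There is a chain $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_h=F^d$ of bounded subspaces such that no member of $\mathcal{L}$ lies strictly between two consecutive terms.
\end{lemma}

\begin{proof}
Start with a maximal chain of $\Delta$-invariant members of $\mathcal{L}$. They are bounded by assumption, so $\Delta$ acts on each of them with determinant of absolute value $1$. Let $U'\subsetneq U''$ be consecutive terms and put $U=U''/U'$. For $U'\subset W\subset U''$ we have $|gv_W|\asymp|gv_{W/U'}|$, uniformly in $g\in\Delta$. So it suffices to construct a chain of the required kind in $U$.

Let $\mathcal{L}(U)$ be the set of subspaces of $U$ of exponent zero. It is closed under sum and intersection, and its only invariant members are $0$ and $U$. All subspaces of $U$ have nonnegative exponent, and $|\det(g|_U)|=1$ for $g\in\Delta$.

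Let $m$ be the least dimension of a nonzero member of $\mathcal{L}(U)$, and call the members of dimension $m$ \mathdef{atoms}. An atom either lies in a given member of $\mathcal{L}(U)$ or meets it trivially. The translates of an atom $W$ span a nonzero invariant member, so they span $U$. Adding translates one at a time gives
\begin{equation}\label{directsum}
U=h_1W\oplus\dots\oplus h_rW,\qquad h_i\in\Delta,\quad r=\dim U/m.
\end{equation}
The partial sums form a chain that cannot be refined in $\mathcal{L}(U)$. Indeed, a member $S'$ with $S\subset S'\subset S\oplus h_iW$ equals $S\oplus(S'\cap h_iW)$. If $W$ is bounded, then so are the partial sums. It therefore suffices to find one bounded atom.

Choose an atom $W$ for which the span $Z\subset\bigwedge^mU$ of $\Delta v_W$ has the least possible dimension. We have $\lambda(Z)=0$, so every nonzero decomposable vector in $Z$ represents an atom. By minimality, a proper invariant subspace of $Z$ contains no nonzero decomposable vector.

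Put
\[
R=\{z\in Z:z\wedge z_2\wedge\dots\wedge z_r=0\text{ for all }z_2,\dots,z_r\in Z\}.
\]
This subspace is invariant, and it is proper by \eqref{directsum}. The function $z\mapsto\sup_{|z_i|\leq1}|z\wedge z_2\wedge\dots\wedge z_r|$ is a norm on $Z/R$. Since $|\det(g|_U)|=1$, we have
\[
|g^{-1}z\wedge z_2\wedge\dots\wedge z_r|=|z\wedge gz_2\wedge\dots\wedge gz_r|.
\]
Hence $\|g^{-1}\|_{Z/R}\ll\|g\|_Z^{r-1}$ for $g\in\Delta$.

Let $Y$ be an irreducible quotient of $Z/R$. Almost surely, both $\|L_n\|_Y$ and $\|L_n^{-1}\|_Y$ are at most $e^{o(n)}$. So for $V=Y$ both sides of the inequality in Theorem \ref{Furst} vanish. As $H$ is connected, every finite index subgroup of $\Delta$ is Zariski dense in $H$, and therefore $Y$ is strongly irreducible. It follows that $\Delta$ has bounded image in $\PGL(Y)$. In other words,
\[
|gy|\asymp\chi(g)|y|\quad(g\in\Delta,\ y\in Y),\qquad\text{where }\chi(g)=|\det(g|_Y)|^{1/\dim Y}.
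\]
The kernel of $Z\to Y$ contains no nonzero decomposable vector. By compactness, the norm of a decomposable vector of $Z$ is comparable to the norm of its image in $Y$. Thus $|gv_W|\asymp\chi(g)$, and \eqref{directsum} gives
\[
1\asymp|gh_1v_W\wedge\dots\wedge gh_rv_W|\ll\chi(g)^r\qquad(g\in\Delta).
\]
A homomorphism to $\mathbb{R}_{>0}$ that is bounded away from zero is trivial. So $\chi=1$, and $W$ is bounded.
\end{proof}

\subsection{Boundedness}
Let $Z_k\subset\Lambda^k$ be the span of the vectors $v_W$ with $W\in\mathcal{L}$ of dimension $k$. It is an invariant subspace of $(\Lambda^k)_{\leq0}$. By Lemma \ref{latticelem}, each of its nonzero decomposable vectors represents a member of $\mathcal{L}$.

\begin{lemma}\label{eigen}
All eigenvalues of every $g\in\Delta$ on $Z_k$ have absolute value $1$.
\end{lemma}

\begin{proof}
We may replace $g$ by a power, and $\mu$ by the measure induced on $\Delta\cap H^\circ(F)$. This changes neither $\mathcal{L}$ nor the condition on finite orbits. So assume that $H$ is connected, and let $(W_j)$ be the chain of Lemma \ref{chain}.

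Write $F^d=\bigoplus_{a\in\mathbb{R}}E_a$, where $E_a$ is $g$-invariant and the eigenvalues of $g$ on $E_a$ have absolute value $e^a$. This decomposition exists over $F$, because the roots of an irreducible polynomial over $F$ all have the same absolute value. It induces a grading of each $\Lambda^k$, and every $g$-invariant subspace of $\Lambda^k$ is graded. If $W\subset F^d$ is graded, then $v_W$ is homogeneous of degree
\[
\deg W=\sum_aa\dim(W\cap E_a).
\]

Any subspace $W$ has a basis whose top homogeneous components are linearly independent. These components span a graded subspace $W^+$, and the top component of $v_W$ is a nonzero multiple of $v_{W^+}$. In the same way, the bottom component of $v_W$ represents a graded subspace $W^-$. In particular, $W$ is graded as soon as $v_W$ is homogeneous.

The vectors $g^nv_{W_j}$, for $n\in\mathbb{Z}$, are bounded, so $v_{W_j}$ is homogeneous of degree $0$. Hence each $W_j$ is graded of degree $0$. Now let $W\in\mathcal{L}$ be graded. The subspace $(W\cap W_j)+W_{j-1}$ belongs to $\mathcal{L}$, so it equals $W_{j-1}$ or $W_j$. The graded space $(W\cap W_j)/(W\cap W_{j-1})$ is therefore zero or isomorphic to $W_j/W_{j-1}$. In both cases it has degree $0$. Summing over $j$ gives $\deg W=0$.

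Finally, let $W\in\mathcal{L}$ be any member of dimension $k$. Since $Z_k$ is graded, it contains $v_{W^+}$ and $v_{W^-}$. So $W^{\pm}\in\mathcal{L}$, and both have degree $0$. This means that $v_W$ is homogeneous of degree $0$. These vectors span $Z_k$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
By Lemma \ref{latticelem}, it suffices to show that $\Delta$ has bounded image in each $\GL(Z_k)$. Choose a finite extension $F'/F$ such that $Z_k\otimes F'$ has an invariant flag with absolutely irreducible quotients $Y_i$. By Burnside's theorem, the image of $\Delta$ spans $\mathrm{End}(Y_i)$. The trace form on a matrix algebra is nondegenerate, and Lemma \ref{eigen} gives $|\mathrm{tr}(gh|_{Y_i})|\leq1$ for all $g,h\in\Delta$. So $\Delta$ acts boundedly on each $Y_i$, and preserves a norm there.

Suppose that $\mu$ has compact support. Split the flag as a flag of vector spaces, and give $Z_k\otimes F'$ the maximum of suitable multiples of these invariant norms. We can choose the multiples so that the off-diagonal blocks of all elements of the compact set $\mathrm{supp}(\mu)\cup\mathrm{supp}(\mu)^{-1}$ have norm at most $1$. By the ultrametric inequality these elements are isometries. Hence so are all elements of $\Delta$.

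Suppose instead that $H^\circ$ is reductive, and let $H_1$ be the image of $H_{F'}$ in $\GL(Z_k\otimes F')$. The kernel of $H_1\to\prod_i\GL(Y_i)$ is a normal unipotent subgroup scheme, so it is finite. The homomorphism is therefore a finite morphism, and induces a proper map on $F'$-points. Since $\Delta$ is bounded in the target, it is bounded in $H_1(F')$.
\end{proof}

\section{Heights and drift}\label{Drift}
In this section $\mu$ has a finite first moment on $\SL_d(F)$, and we assume that \emph{every subspace of $F^d$ is expanded or bounded}. Then $\Delta$ acts boundedly on the span $Z_k$ of the decomposable vectors in $(\Lambda^k)_{\leq0}$. We choose the norm on $\Lambda^k$ so that its restriction to $Z_k$ is $\Delta$-invariant. On $\Lambda^0=\Lambda^d=F$ we use the absolute value. Fix $b_*\geq1$ larger than all exponents of all the $\Lambda^k$.

\subsection{The height of a vector}
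For $v\in\Lambda^k$ put
\[
M_s(v)=\max\Bigl(|v|,\ \max_{b>0}e^{sb}|v|_b\Bigr),
\]
where $b$ runs over the positive exponents of $\Lambda^k$. For $s,s'\geq0$ we have
\begin{equation}\label{growth}
M_s(v)\leq M_{s+s'}(v)\leq e^{b_*s'}M_s(v).
\end{equation}
Clearly $N_s\leq M_s$. No nonzero decomposable vector lies in $(\Lambda^k)_{<0}$. By compactness, decomposable vectors therefore satisfy $|v|_{b_0}\gg|v|$, where $b_0$ is the least nonnegative exponent. Thus $M_s\asymp N_s$ on decomposable vectors, uniformly in $s$. Corollary \ref{mother} then gives a constant $C_0$ such that
\begin{equation}\label{motherM}
M_s(u)\,M_s(u\wedge y\wedge y')\leq C_0\,M_s(u\wedge y)\,M_s(u\wedge y')
\end{equation}
for all $s\geq0$ and all decomposable $u,y,y'$.

\begin{definition}
Let $a>0$ be a parameter, and put $\varepsilon_k=e^{-ak(d-k)}$ for $0\leq k\leq d$. For $0<k<d$ and a nonzero decomposable $v\in\Lambda^k$, put
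\[
\sigma(v)=\min_{b>0}\frac1b\log\frac{\varepsilon_k}{|v|_b}\in\mathbb{R}\cup\{\infty\},\qquad
\tau(v)=\begin{cases}\sigma(v)&\text{if }|v|\leq\varepsilon_k,\\0&\text{if }|v|>\varepsilon_k.\end{cases}
\]
The minimum is over the positive exponents of $\Lambda^k$, and is $\infty$ if there are none. We call $\tau(v)\in[0,\infty]$ the \mathdef{height} of $v$.
\end{definition}

The height is the predicted time for $v$ to reach size $\varepsilon_k$. Precisely, for $s>0$,
\begin{equation}\label{heightM}
\tau(v)\geq s\iff M_s(v)\leq\varepsilon_k.
\end{equation}
It is finite whenever $\beta(v)>0$. The height jumps when $|v|$ crosses $\varepsilon_k$, but the next lemma shows that the walk cannot produce a large jump in a short step.

\begin{lemma}\label{Lipschitz}
There is a constant $C_1>0$, independent of $a$, such that for $0<k<d$, all $g\in\Delta$ and all nonzero decomposable $v\in\Lambda^k$:
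\begin{enumerate}
\item $\sigma(gv)\leq\sigma(v)+C_1\ell(g)$;
\item if $|v|>\varepsilon_k$, then $\tau(gv)\leq C_1\ell(g)$.
\end{enumerate}
In particular $\tau(gv)\leq\tau(v)+C_1\ell(g)$.
\end{lemma}

\begin{proof}
Choose $c>0$ such that $g^{\pm1}$ has operator norm at most $e^{c\ell(g)}$ on every $\Lambda^k$. The subspaces $(\Lambda^k)_{<b}$ are invariant, so $|gv|_b\geq e^{-c\ell(g)}|v|_b$. This gives (1).

For (2) put $w=gv$. We may assume that $|w|\leq\varepsilon_k<|v|$. Since $g$ is an isometry on $Z_k$, we have $w\notin Z_k$, and so $\beta(w)>0$. Let $b_1$ be the least positive exponent of $\Lambda^k$, and put $s=\tau(w)<\infty$. As $|w|\geq e^{-c\ell(g)}\varepsilon_k$, we have
\[
\dist(w,(\Lambda^k)_{\leq0})=|w|_{b_1}\leq e^{-b_1s}\varepsilon_k\leq e^{c\ell(g)-b_1s}|w|.
\]
By Lemma \ref{Greenberg} there is $z\in Z_k$ with $|w-z|\leq Ce^{\theta(c\ell(g)-b_1s)}|w|$. Suppose that $s>C_1\ell(g)$. If $C_1$ is large in terms of $c$, $b_1$, $C$ and $\theta$, we get $|w-z|\leq e^{-c\ell(g)}|w|$. Then $|g^{-1}z|=|z|\leq|w|$, and
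\[
|v|\leq\max\bigl(|g^{-1}z|,|g^{-1}(w-z)|\bigr)\leq|w|,
\]
a contradiction.
\end{proof}

\subsection{Systems of vectors}
Let $\Gamma$ be a discrete subgroup of a closed subgroup $G\subset\SL_d(F)$ that contains $\Delta$, and put $X=G/\Gamma$. From now on we identify vectors that differ by a factor in $\mathcal{O}^\times$. This affects neither norms nor heights.

\begin{definition}\label{sysdef}
A \mathdef{cusp system} for $X$ is a $\Gamma$-invariant set $\mathcal{V}$ of nonzero decomposable vectors in $\bigsqcup_{0<k<d}\Lambda^k$ with the following properties, where $\mathcal{V}(g\Gamma)=g\mathcal{V}$:
\begin{enumerate}
\item every bounded set contains only finitely many elements of $\mathcal{V}$;
\item for every $\delta>0$, the set $\{x\in X:|v|\geq\delta\text{ for all }v\in\mathcal{V}(x)\}$ is relatively compact.
\end{enumerate}
The \mathdef{height} of $x\in X$ is $\varphi(x)=\sup_{v\in\mathcal{V}(x)}\tau(v)$. The system is \mathdef{separated} if for every $D>0$ the following holds for all sufficiently large $a$:
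\begin{enumerate}
\item[(3)] for every $x\in X$, every real $T\geq\max(\varphi(x),D)$ and every $k$, at most one $v\in\mathcal{V}(x)\cap\Lambda^k$ satisfies $\tau(v)>T-D$.
\end{enumerate}
\end{definition}

By \eqref{growth} and \eqref{heightM},
\begin{equation}\label{proper}
\varphi(x)\leq R\implies|v|\geq\varepsilon_ke^{-b_*(R+1)}\quad\text{for all }v\in\mathcal{V}(x)\cap\Lambda^k.
\end{equation}
So the sublevel sets of $\varphi$ are relatively compact.

\begin{proposition}\label{criterion}
Suppose that $X$ has a separated cusp system. Then the walk on $X$ is recurrent. If $\mu$ has compact support, there are $\alpha>0$ and constants $C_x$ such that, for all $n$ and $\delta$,
\[
\PP(|v|<\delta\text{ for some }v\in\mathcal{V}(L_nx))\leq C_x\delta^\alpha.
\]
If every nonzero proper subspace of $F^d$ is expanded, the walk is uniformly recurrent.
\end{proposition}

\begin{proof}
We choose four constants, in the following order.
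\begin{itemize}
\item Choose $0<\eta<\frac12$ such that $C_1\EE[\ell(L_n)1_E]\leq n/8$ for all $n\geq1$ and every event $E$ of probability at most $\eta$, on any probability space carrying the walk. This is possible because $\ell(L_n)\leq\sum_{i\leq n}\ell(g_i)$ and $\ell$ is integrable.
\item By Proposition \ref{FKprop}(3), choose $m\geq1$ such that the following holds for each $k$ and each $v\in\Lambda^k$. With probability at least $1-\eta/(2d)$, we have $|L_mv|_b\geq e^{mb/2}|v|_b$ for all positive exponents $b$. For decomposable $v$, this event implies $\sigma(L_mv)\leq\sigma(v)-m/2$.
\item Choose $D>m$ such that $\PP(C_1\ell(L_m)>D-m)\leq\eta/2$.
\item Let $a$ be any number large enough for condition (3) of Definition \ref{sysdef} to hold with this $D$.
\end{itemize}
Note that $\eta$, $m$ and $D$ do not depend on $a$.

Let $x$ be a point with $\varphi(x)<\infty$, and put $T=\max(\varphi(x),D)$. By Lemma \ref{Lipschitz} we always have
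\begin{equation}\label{always}
\varphi(L_mx)\leq T+C_1\ell(L_m).
\end{equation}
We claim that
\begin{equation}\label{usually}
\PP\bigl(\varphi(L_mx)\leq T-m/2\bigr)\geq1-\eta.
\end{equation}
Call $v\in\mathcal{V}(x)$ critical if $\tau(v)>T-D$. There are fewer than $d$ critical vectors. So with probability at least $1-\eta$ we have both $C_1\ell(L_m)\leq D-m$ and $\sigma(L_mv)\leq\sigma(v)-m/2$ for every critical $v$. Assume this, and let $v\in\mathcal{V}(x)\cap\Lambda^k$. There are three cases.
\begin{itemize}
\item If $|v|>\varepsilon_k$, then $\tau(L_mv)\leq D-m\leq T-m$ by Lemma \ref{Lipschitz}(2).
\item If $|v|\leq\varepsilon_k$ and $v$ is not critical, then $\sigma(L_mv)\leq(T-D)+(D-m)$ by Lemma \ref{Lipschitz}(1).
\item If $v$ is critical, then $\sigma(v)=\tau(v)\leq T$, so $\sigma(L_mv)\leq T-m/2$.
\end{itemize}
Since $\tau\leq\max(\sigma,0)$ and $T>m$, this proves \eqref{usually}.

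Let $Q\colon(0,1)\to\mathbb{R}$ be the quantile function of $C_1\ell(L_m)$. Put $\xi(u)=-m/2$ for $u\leq1-\eta$ and $\xi(u)=Q(u)$ for $u>1-\eta$. By \eqref{always} and \eqref{usually}, the quantile function of $\varphi(L_mx)-T$ is at most $\xi$, for every $x$ of finite height. By the choice of $\eta$,
\[
\int_0^1\xi(u)\,du\leq-\frac m4+\frac m8<0.
\]

Now fix a starting point $x$. By condition (1) of Definition \ref{sysdef}, we may take $a$ so large that $\varphi(x)<\infty$. Put $x_j=L_{jm}x$. Apply the randomized quantile transform at each step, conditionally on the past. On a larger probability space this gives independent random variables $\xi_1,\xi_2,\dots$, each with the law of $\xi$, such that
\[
\varphi(x_j)\leq\max(\varphi(x_{j-1}),D)+\xi_j.
\]
Extend them to an independent and identically distributed sequence indexed by $\mathbb{Z}$, and put
\[
Y_j=\sup_{i\leq j}(\xi_{i+1}+\dots+\xi_j).
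\]
The sequence $(Y_j)$ is stationary and ergodic. It is almost surely finite because $\xi$ has negative mean. By induction on $j$,
\begin{equation}\label{queue}
\varphi(x_j)\leq\max\bigl(\varphi(x)+\xi_1+\dots+\xi_j,\ D+Y_j\bigr)\leq\max(\varphi(x),D)+Y_j.
\end{equation}
For $jm\leq n<(j+1)m$, Lemma \ref{Lipschitz} gives $\varphi(L_nx)\leq\varphi(x_j)+Y'_j$, where the variables $Y'_j=C_1\sum_{jm<i\leq(j+1)m}\ell(g_i)$ are independent and identically distributed.

Thus the variables $\varphi(L_nx)$ are tight, which gives property (1) of Definition \ref{recdef}. Property (2) follows from the ergodic theorem, applied to the events $Y_j>R$ and $Y'_j>R$ for large $R$.

If $\mu$ has compact support, then $\xi$ and $Y'_j$ are bounded. Choose $\kappa>0$ with $\EE e^{\kappa\xi_1}<1$. Summing a geometric series gives $\EE e^{\kappa Y_j}<\infty$. The tail bound, with $\alpha=\kappa/b_*$, then follows from \eqref{proper} and \eqref{queue}.

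If all nonzero proper subspaces are expanded, then $\varphi$ is finite everywhere, so one value of $a$ serves for all $x$. Since $\xi_1+\dots+\xi_j\to-\infty$, the first inequality in \eqref{queue} gives uniform recurrence.
\end{proof}

\section{Recurrence on homogeneous spaces}\label{Applications}
We now construct separated cusp systems and deduce the theorems of the introduction.

\subsection{The space of lattices}
For $x\in X_d$ let $\mathcal{V}(x)$ be the set of vectors $e_1\wedge\dots\wedge e_k$, where $0<k<d$ and $e_1,\dots,e_k$ is part of an $A$-basis of $x$. By Mahler's criterion this defines a cusp system.

\begin{lemma}\label{separated}
Under the assumptions of \S\ref{Drift}, this cusp system is separated.
\end{lemma}

\begin{proof}
Let $T\geq\max(\varphi(x),D)$, and suppose that two distinct vectors $v,v'\in\mathcal{V}(x)\cap\Lambda^k$ have height greater than $T-D$. By \eqref{growth} and \eqref{heightM},
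\[
M_{T+1}(v)\,M_{T+1}(v')\leq e^{2b_*(D+1)}\varepsilon_k^2.
\]
The corresponding direct summands of $x$ intersect in a direct summand of rank $k-j$, for some $j\geq1$. So we can write $v=u\wedge y$ and $v'=u\wedge y'$, where $u\in\bigwedge^{k-j}x$ and $u\wedge y\wedge y'\in\bigwedge^{k+j}x$ are nonzero and decomposable.

Every nonzero decomposable $w\in\bigwedge^ix$ satisfies $M_{T+1}(w)\geq\varepsilon_i$. For $0<i<d$ this follows from \eqref{heightM}, because $w$ is a nonzero $A$-multiple of an element of $\mathcal{V}(x)$ and $\varphi(x)\leq T$. For $i=0$ and $i=d$ it holds because $|w|\geq1=\varepsilon_i$. Now \eqref{motherM} gives
\[
e^{2aj^2}\varepsilon_k^2=\varepsilon_{k-j}\varepsilon_{k+j}\leq C_0e^{2b_*(D+1)}\varepsilon_k^2.
\]
This is impossible once $e^{2a}>C_0e^{2b_*(D+1)}$.
\end{proof}

\begin{lemma}\label{obstruction}
Let $\mu$ have compact support, and let $W$ be a subspace with finite $\Delta$-orbit that is neither expanded nor bounded. There is $x\in X_d$ such that $\limsup_n\PP(L_nx\in K)\leq\frac12$ for every compact set $K$.
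\end{lemma}

\begin{proof}
The subspace $W$ is nonzero and proper, so we can choose $x$ with $v_W\in\mathcal{V}(x)$. It suffices to show that $\liminf_n\PP(|L_nv_W|<\delta)\geq\frac12$ for every $\delta>0$. This is clear if $\beta(W)<0$, so assume that $\beta(W)=0$.

Let $\Delta'$ be the stabilizer of $W$ in $\Delta$, with return times $n_j$. The homomorphism $\psi(g)=\log|\det(g|_W)|$ on $\Delta'$ is nonzero, because $W$ is not bounded. So $\psi(L_{n_j})$ is a real random walk whose steps are not almost surely zero. They have mean $\beta(W)\EE n_1=0$. They have finite variance, because $\mu$ has compact support and $n_1$ has an exponential tail.

For $n_j\leq n<n_{j+1}$ we have $\log|L_nv_W|=\psi(L_{n_j})+O(n_{j+1}-n_j)$, and the error is almost surely $O(\log n)$. Moreover $j/n\to1/\EE n_1$ almost surely. By Anscombe's form of the central limit theorem, $n^{-1/2}\log|L_nv_W|$ converges in law to a nondegenerate centered Gaussian. Hence $\PP(|L_nv_W|<\delta)\to\frac12$.
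\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Lemma \ref{obstruction} shows that (1) implies (2), and Proposition \ref{dichotomy} shows that (2) implies (3). Under (3), Lemma \ref{separated} and Proposition \ref{criterion} give (1) and the tail bound. They also give uniform recurrence when all nonzero proper subspaces are expanded.

Conversely, suppose that the walk is uniformly recurrent. Then (2) holds by Lemma \ref{obstruction}, and hence so does (3). Suppose that some nonzero proper subspace $W$ is bounded. Given a compact set $K$, choose $x$ such that $\mathcal{V}(x)$ contains a sufficiently small multiple of $v_W$. The whole orbit $\Delta x$ then avoids $K$, which contradicts uniform recurrence.
\end{proof}

\begin{remark}
In condition (2) it is not enough to consider invariant subspaces. If $\Delta$ is the normalizer of the diagonal torus in $\SL_2(F)$, then no line is invariant, but the two coordinate axes are neither expanded nor bounded. In characteristic $2$ this group is generated by unipotent elements. This is why the hypothesis in Theorem \ref{mainB}(a) is placed on $H^\circ$.
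\end{remark}

\subsection{Arbitrary lattices}
We begin with the linear consequence of the hypotheses of Theorem \ref{mainB}.

\begin{lemma}\label{nochar}
Let $\mu$ be a measure on $\SL_d(F)$ that satisfies \textup{(a)} or \textup{(b)} of Theorem \ref{mainB}. Then every subspace of $F^d$ is expanded or bounded, and the walk on $X_d$ is recurrent.
\end{lemma}

\begin{proof}
A subspace $W$ with finite $\Delta$-orbit is invariant under $H^\circ$. This group has no nontrivial characters, so it fixes $v_W$, and $W$ is bounded. Now apply Proposition \ref{dichotomy}, Lemma \ref{separated} and Proposition \ref{criterion}.
\end{proof}

We use the following structure theorem.

\begin{theorem}\label{structure}
Let $G=\prod_i\mathbf{G}_i(F_i)$ be a finite product, where the $F_i$ are local fields of characteristic $p$ and each $\mathbf{G}_i$ is adjoint, absolutely simple and isotropic. Let $\Gamma\subset G$ be an irreducible lattice that is not cocompact.
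\begin{enumerate}
\item Suppose that the sum of the ranks is at least $2$. Then $\Gamma$ is arithmetic. That is, there are a global function field $E$, a finite set $S$ of places, and an adjoint absolutely simple $E$-group $\mathbf{M}$, together with an isomorphism $G\cong\prod_{v\in S}\mathbf{M}(E_v)$ under which $\Gamma$ is commensurable with $\mathbf{M}(\mathcal{O}_S)$. This isomorphism is induced by isomorphisms of local fields and of algebraic groups.
\item Suppose that $G$ has rank $1$. Then its Bruhat--Tits tree contains a $\Gamma$-invariant family of pairwise disjoint horoballs, forming finitely many orbits, such that $\Gamma$ acts cocompactly on the complement of their interiors.
\end{enumerate}
\end{theorem}

Part (1) is the arithmeticity theorem of \cite{Ven88} and \cite[Chapter IX]{Mar91}. The finite generation that it requires is proved in \cite{Rag89} when all factors have rank one, and in \cite[Chapter III]{Mar91} otherwise. Part (2) is due to \cite{Rag89} and \cite{Lub91}; see \cite{Pau04} for the formulation in terms of horoballs.

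\begin{proof}[Proof of Theorem \ref{mainB}]
The adjoint group of $\mathbf{G}$ is a product of groups $\mathrm{Res}_{F_i/F}\mathbf{G}_i$, with $F_i/F$ finite separable and $\mathbf{G}_i$ absolutely simple. Let $G'$ be the product of the isotropic $\mathbf{G}_i(F_i)$. The map $G\to G'$ has compact kernel, and its image is closed, normal and cocompact. So the image $\Gamma'$ of $\Gamma$ is a lattice, and $G/\Gamma\to G'/\Gamma'$ is proper. The Zariski closure $H_i$ of the image of $\Delta$ in $\mathbf{G}_i$ is a quotient of $H_{F_i}$. Hence the image of $\mu$ in each factor again satisfies (a) or (b).

The lattice $\Gamma'$ is commensurable with a product of irreducible lattices, and there is nothing to prove for a cocompact one. We may therefore assume that $G$ and $\Gamma$ are as in Theorem \ref{structure}, with the hypothesis holding in each factor.

\emph{Higher rank.} We may assume that $G=\prod_{v\in S}\mathbf{M}(E_v)$ and $\Gamma=\mathbf{M}(\mathcal{O}_S)$, with respect to an embedding $\mathbf{M}\subset\SL_r$ over $E$. By Riemann--Roch there is $t\in E$ whose set of poles is exactly $S$, and which has a pole of order prime to $p$. Then $E/\mathbb{F}_p(t)$ is separable. We now take $F=\mathbb{F}_p((t^{-1}))$ and $A=\mathbb{F}_p[t]$. The ring $\mathcal{O}_S$ is a free $A$-module, and $\mathcal{O}_S\otimes_AF=\prod_{v\in S}E_v$.

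Restriction of scalars embeds $G$ as a closed subgroup of $\SL_d(F)$, where $d=r[E:\mathbb{F}_p(t)]$, and $\Gamma=G\cap\SL_d(A)$. Since $\Gamma$ is a lattice in $G$, the map $G/\Gamma\to X_d$ is proper \cite[Theorem 1.13]{Rag72}. The embedding preserves the moment assumption.

Let $\widetilde H$ be the Zariski closure of $\Delta$ in $\SL_d$. By separability, $\widetilde H_{\overline F}$ is a subgroup of a product of copies of $\mathbf{M}$, one for each $F$-embedding $E_v\to\overline F$ with $v\in S$. Its projection to each factor is the base change of the corresponding $H_i$. The radical of $\widetilde H^\circ_{\overline F}$ maps into the radical of each projection. It is therefore unipotent in case (a) and trivial in case (b). By Lemma \ref{nochar} the walk on $X_d$ is recurrent, and hence so is the walk on $G/\Gamma$.

\emph{Rank one.} Here $G=\mathbf{G}(F)$ with $\mathbf{G}$ adjoint and absolutely simple. Embed $G$ in $\SL(\mathfrak{g})=\SL_d(F)$ by the adjoint representation. By Lemma \ref{nochar} the assumptions of \S\ref{Drift} hold, so it suffices to find a separated cusp system.

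Fix a vertex $o$ of the tree. Let $B$ be one of the horoballs of Theorem \ref{structure}(2), and $f_B$ the Busemann function with $B=\{f_B\leq0\}$. Let $P$ be the parabolic subgroup that fixes the center of $B$. Put $v_B=v_{\mathfrak{u}}$, where $\mathfrak{u}\subset\mathfrak{g}$ is the Lie algebra of the unipotent radical of $P$. The functions
\[
g\mapsto\log\frac{|gv_B|}{|v_B|},\qquad g\mapsto f_B(g^{-1}o)-f_B(o)
\]
are continuous homomorphisms $P\to\mathbb{R}$. They vanish on the unipotent radical, so they are determined by their restrictions to a split torus of rank one. Both are negative on the elements of this torus that contract $\mathfrak{u}$. Thus the first is $\kappa$ times the second, for some $\kappa>0$ that does not depend on $B$. As $P$ is cocompact in $G$, we obtain
\begin{equation}\label{Busemann}
\log|gv_B|=\kappa f_B(g^{-1}o)+O(1)\qquad(g\in G).
\end{equation}

Choose $v_B$ for one horoball in each $\Gamma$-orbit, and put $v_{\gamma B}=\gamma v_B$. This is well defined up to $\mathcal{O}^\times$, because the stabilizer of $B$ preserves $f_B$. With these choices \eqref{Busemann} is uniform in $B$.

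Let $\mathcal{V}$ be the set of all $v_B$. Only finitely many of the disjoint horoballs meet a given ball, which gives condition (1) of Definition \ref{sysdef}. Condition (2) follows from \eqref{Busemann} and the cocompactness in Theorem \ref{structure}(2). Finally, for large $a$, the inequality $\tau(gv_B)>0$ forces $g^{-1}o\in B$, and this holds for at most one $B$. So $\mathcal{V}$ is separated, and Proposition \ref{criterion} applies.
\end{proof}

As in \cite{BQ12}, recurrence implies the finiteness of invariant measures.

\begin{corollary}
Assume the hypotheses of Theorem \ref{mainB}, or the equivalent conditions of Theorem \ref{mainA}. Then every $\Delta$-invariant ergodic Radon measure on the homogeneous space is finite. In particular, every closed discrete $\Delta$-orbit is finite.
\end{corollary}

\begin{proof}
Suppose that $\nu$ is an infinite measure of this kind. The operator $Pf(x)=\int f(gx)\,d\mu(g)$ is an average of unitary operators on $L^2(\nu)$. Its fixed vectors are therefore $\Delta$-invariant, and so they vanish. By the mean ergodic theorem, the Ces\`aro averages of $P^n1_K$ tend to $0$ in $L^2(\nu)$ for every compact $K$. So the set of $x$ with $P^n1_K(x)\geq\frac12$ for all $n$ is null. By recurrence, countably many of these sets cover the space, a contradiction.
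\end{proof}

\subsection{Unbounded steps}
We finish by showing that compact support is needed in Theorem \ref{mainA} and in Theorem \ref{mainB}(a).

\begin{proposition}\label{sharp}
There is a probability measure $\mu$ on the upper unipotent subgroup of $\SL_2(F)$, with $\int\|g\|^c\,d\mu(g)<\infty$ for all $c>0$, whose walk on $X_2$ is not recurrent.
\end{proposition}

\begin{proof}
Write $u(r)=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$. Put $r_j=t^{j^2}$, let $S_j$ be the $\mathbb{F}_q$-span of $r_1,\dots,r_j$, and let $\mu_j$ be the uniform measure on the finite group $u(S_j)$. Put $\mu=\sum_jp_j\mu_j$. We take positive weights $p_j$ that decrease so fast that all the stated moments are finite and $\sum_{i>j}p_i=o(p_j)$. Choose integers $m_j$ with $m_jp_j\to\infty$ and $m_j\sum_{i>j}p_i\to0$. With probability tending to $1$, the first $m_j$ steps use $\mu_j$ at least once and use no $\mu_i$ with $i>j$. So the total variation distance between $\mu_j$ and the law of $L_{m_j}$ tends to $0$.

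Put $\delta_j=|r_{j-1}/r_j|^{1/2}$, which tends to $0$. Let $\Omega_j\subset X_2$ be the open set of lattices that contain a nonzero vector $(y_1,y_2)$ with
\[
|y_1+r_jy_2|<\delta_j,\qquad|r_{j-1}y_2|<\delta_j.
\]
If $x\in\Omega_j$ and $r\in r_j+S_{j-1}$, then $u(r)x$ contains a nonzero vector of norm less than $\delta_j$. This set of elements $u(r)$ has $\mu_j$-measure $1/q$. So the laws of $L_nx$ are not tight if $x$ lies in infinitely many $\Omega_j$.

The lattices that contain a nonzero vector $(y,0)$ are dense in $X_2$. If $x$ is one of them, the lattices $\left(\begin{smallmatrix}1&0\\-1/r_j&1\end{smallmatrix}\right)x$ converge to $x$. They contain $(y,-y/r_j)$, so they lie in $\Omega_j$ for large $j$. Thus $\bigcup_{j\geq J}\Omega_j$ is open and dense for every $J$. By Baire's theorem, some $x$ lies in infinitely many $\Omega_j$.
\end{proof}

\appendix
\section{The Furstenberg--Kifer filtration}\label{FK}
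The results of \cite{FK83} are stated over $\mathbb{R}$. Their argument works over $F$, and we give it here with the uniformity that we use.

\begin{lemma}\label{triangular}
If $V'\subset V$ is an invariant subspace, then $\lambda(V)=\max(\lambda(V'),\lambda(V/V'))$.
\end{lemma}

\begin{proof}
The inequality $\geq$ is clear. For the converse, write the action in block triangular form. Conjugating by a block scalar matrix multiplies the off-diagonal block by an arbitrarily small constant and does not change $\lambda(V)$. By dominated convergence, $\lambda(V)\leq\frac1n\EE\log\|L_n\|_{V'\oplus V/V'}$ for every $n$. So $\lambda(V)\leq\lambda(V'\oplus V/V')$, which is the stated maximum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FKprop}]
Lemma \ref{triangular} gives $\beta(v+v')\leq\max(\beta(v),\beta(v'))$. So the sets $V_{<b}$ and $V_{\leq b}$ are nested invariant subspaces, and (1) follows. The lemma also shows that $\lambda(V_{<b})<b$, and hence that every nonzero invariant subspace of $Y=V/V_{<b}$ has top exponent at least $b$. The quotient norm on $Y$ is $|\cdot|_b$. We may assume that $Y\neq0$.

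Put $c_n=\min_{y\in Y\smallsetminus\{0\}}\EE\log(|L_ny|/|y|)$. We claim that $\liminf c_n/n\geq b$. The function $\psi(y)=\int\log(|gy|/|y|)\,d\mu(g)$ is continuous on the projective space of $Y$. If $y_n$ is a minimizer, then $c_n/n$ is the integral of $\psi$ against the average of the laws of the lines $L_jy_n$, for $0\leq j<n$. If the claim fails, a limit of these averages is a stationary measure $\nu$ with $c:=\int\psi\,d\nu<b$. We may take $\nu$ ergodic.

By Birkhoff's theorem, for $\nu$-almost every $y$ we have $\frac1n\log|L_ny|\to c$ almost surely. The span of the support of $\nu$ is invariant and has a basis of such vectors. So its top exponent is at most $c<b$. This contradiction proves the claim.

Given $\eta>0$, choose $m$ with $c_m\geq m(b-\eta/4)$, and put $h_i=g_{im}\cdots g_{(i-1)m+1}$. Then $\log(|L_{jm}y|/|y|)=\sum_{i\leq j}\zeta_i$, where $|\zeta_i|\leq C\ell(h_i)$ and the conditional expectation of $\zeta_i$ given $h_1,\dots,h_{i-1}$ is at least $c_m$. Choose $R$ with $C\,\EE[\ell(h_1)1_{\ell(h_1)>R}]\leq m\eta/8$.

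The truncated terms $\zeta_i1_{\ell(h_i)\leq R}$ are bounded and have conditional expectation at least $m(b-3\eta/8)$, so Azuma's inequality applies to them, uniformly in $y$. The remaining terms are bounded in absolute value by the independent variables $C\ell(h_i)1_{\ell(h_i)>R}$. These do not depend on $y$ and obey the law of large numbers. An incomplete last block contributes $o(n)$, again with a bound independent of $y$. It follows that
\[
\log\frac{|L_ny|}{|y|}\geq n(b-\eta)
\]
with probability tending to $1$ uniformly in $y$, and also almost surely for all large $n$ when $y$ is fixed. The first statement is (3). The second, with $b=\beta(v)$, gives the lower bound in (2). The upper bound in (2) holds by the definition of $\beta(v)$.
\end{proof}

\end{document}
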